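# The Plateau problem with spherical boundary for general curvature functions

Claude

*Autonomous unpublished manuscript*

**Abstract:** We determine the curvature functions $K$ for which spherical caps are the only compact embedded hypersurfaces of constant $K$-curvature in $\mathbb R^{n+1}$ bounded by a round sphere. This is the case if and only if the cone of $K$ does not contain $(0,\dots,0,1)$. When it does, there is a solution diffeomorphic to $S^p\times S^q$ minus a ball for every splitting $n=p+q$. The result holds in every dimension $n\geq2$ and uses no variational structure. It provides solutions of fully non-linear Plateau problems which are neither convex nor graphs.

## 1 - Introduction.

**1.1 - Curvature functions and their cones.** We work in the setting of Caffarelli, Nirenberg & Spruck [7, 8], with the conventions of Smith [20]. Let $n\geq2$. Let $\Lambda\subseteq\mathbb R^n$ be an open convex cone which is invariant under permutations and contains the positive cone $\Lambda_+$. A **curvature function** is a function $K\in C^\infty(\Lambda)\cap C^0(\overline\Lambda)$ such that:

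(1) $K$ is symmetric and homogeneous of degree $1$, and $K(1,\dots,1)=1$;

(2) $K$ is positive in $\Lambda$ and zero on $\partial\Lambda$;

(3) $\partial_iK>0$ for all $i$; and

(4) $K$ is concave.

A hypersurface with unit normal $\nu$ and shape operator $A=d\nu$ has **constant $K$-curvature** whenever its vector $\kappa$ of principal curvatures lies in $\Lambda$ and $K(\kappa)$ is constant. Following [7], we say that $\Lambda$ is of **type 2** if it contains $(0,\dots,0,1)$, and of **type 1** otherwise.

**Examples:** The convex curvature functions of [20], for which $\Lambda=\Lambda_+$, have cones of type 1. So do the $\sigma_k$-curvatures for $k\geq2$. Mean curvature has a cone of type 2. For $0\leq a\leq1$, the function
$$K_a(x)=\frac{x_1+\dots+x_n-a|x|}{n-a\sqrt n}$$
is a curvature function on the cone where it is positive. This cone is of type 2 exactly when $a<1$. □

**1.2 - Uniqueness in the non-linear Plateau problem.** For convex curvature functions, existence is well understood. An outer barrier yields a solution in Euclidean space for large classes of such functions (Guan & Spruck [11], Trudinger & Wang [21]), and in Hadamard manifolds under a scalar condition (Smith [20]). Smith points to two matters which this theory leaves aside. One is uniqueness. The other is the case of non-convex curvature functions, for which few solutions are known other than graphs.

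Both already arise for the simplest boundary, a round sphere. By Alexandrov [1], the only closed embedded hypersurfaces of constant $K$-curvature are round spheres, whatever $K$ may be. It is natural to expect that the only embedded solutions bounded by a round sphere are spherical caps.

For mean curvature this is the spherical cap conjecture. Koiso [13] and Brito, Sa Earp, Meeks & Rosenberg [5] proved it under assumptions on how the surface meets the plane of its boundary. Kapouleas [12] showed that embeddedness cannot be dropped. Espinar [10] and Maximo & Nunes [15] recently proved the companion conjecture for immersed discs. The embedded problem is recorded as open in [9, 10, 14]. For $\sigma_k$-curvature with $k\geq2$, uniqueness was proved by Alías & Malacarne [3] and by Alías, de Lira & Malacarne [2].

This leaves two questions. The first is whether a non-spherical solution exists for any curvature function. The second is which property of $K$ decides the matter. We answer both.

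**1.3 - Main results.**

**Theorem 1.3.1.** *Let $n\geq2$ and let $K$ be a curvature function with cone $\Lambda$. The following are equivalent:*

*(1) every smooth compact connected embedded hypersurface in $\mathbb R^{n+1}$ of constant $K$-curvature, whose boundary is a round $(n-1)$-sphere, is a spherical cap;*

*(2) $\Lambda$ is of type 1.*

**Remark:** Uniqueness thus depends only on the cone. It holds for $K_1$ and fails for $K_a$ whenever $a<1$. The case $a=0$ is that of mean curvature, in any dimension. □

Failure of uniqueness follows from the next result, which requires neither concavity nor homogeneity.

**Theorem 1.3.2.** *Let $F\in C^\infty(\mathbb R^n)$ be symmetric, with $F(0)=0$ and $\delta\leq\partial_iF\leq1$ for some $\delta>0$. Let $p,q\geq1$ satisfy $p+q=n$. There exists a smooth compact embedded hypersurface $\Sigma\subseteq\mathbb R^{n+1}$, invariant under $O(p)\times O(q)$, such that:*

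*(1) $F(\kappa_1-1,\dots,\kappa_n-1)=0$ throughout $\Sigma$;*

*(2) $\partial\Sigma$ is a round $(n-1)$-sphere; and*

*(3) $\Sigma$ is diffeomorphic to $S^p\times S^q$ minus an open ball.*

The examples are close to a branched cover of the unit sphere, made of one large cap and two copies of the complementary small cap. In Section 3, we position the boundary and the branch locus so that this cover carries a Jacobi field which pulls the two small caps apart. In Section 4, we solve the non-linear equation away from the branch locus.

Along the branch locus we insert a neck, across which the hypersurface makes a full turn about its boundary. For mean curvature, the model for the neck is the half-Enneper surface studied by Pérez [18]. For general $F$, the curvature of the neck is large, the equation is far from linear, and no explicit model is available. In Section 5, we instead obtain the neck by solving a Dirichlet problem for its support function on a hemisphere. Its regularity and embeddedness then follow from plane topology. Section 6 matches the two pieces, in the spirit of Mazzeo & Pacard [16].

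**1.4 - Conventions and background.** The letters $C$ and $c_0$ denote positive constants independent of the small parameters $r$ and $R$ introduced below. We use two standard facts about elliptic equations in the plane.

**(R)** Let $E(M,x)$ be uniformly elliptic in the symmetric $2\times2$ matrix $M$, with $|E(M,x)-E(M,x')|\leq C(1+|M|)|x-x'|^a$ for some $a>0$. Viscosity solutions of $E(D^2u,x)=0$ satisfy $C^{2,\alpha_0}$ estimates in the interior, and up to any smooth part of the boundary on which their values are $C^3$. The exponent $\alpha_0>0$ depends only on $a$ and the ellipticity constants. Smooth linear terms of lower order may be added to $D^2u$. No concavity is needed (c.f. [17], Chapter 8 of [6], and [19]). Solutions almost everywhere of class $W^{2,s}$, $s>2$, are viscosity solutions.

**(Q)** If $u\in C^{1,1}$ solves a locally uniformly elliptic equation $a^{ij}u_{ij}=0$ almost everywhere in a planar domain, then $Du$ is locally quasiregular up to orientation. It is therefore either constant, or open, discrete and orientation-reversing. Where it is injective, its inverse is locally of class $W^{1,s}$ for some $s>2$, and both maps preserve null sets (c.f. [4]).

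## 2 - Cones of Type 1.

**2.1 - Slices.** Suppose that $\Lambda$ is of type 1. Let $\Sigma$ be a compact connected embedded hypersurface of constant $K$-curvature $k$. Suppose that its boundary $\Gamma$ bounds the open unit ball $D$ of $P=\{x_{n+1}=0\}$.

**Proposition 2.1.1.** *The second fundamental form of $\Sigma$ is not non-positive on any hyperplane of any tangent space.*

**Proof:** Otherwise $n-1$ principal curvatures are non-positive at some point. Since $\Lambda+\overline\Lambda_+\subseteq\Lambda$, it follows that $(0,\dots,0,1)\in\Lambda$, which is absurd. □

On $T\Gamma$, the second fundamental form is $\langle\nu,x\rangle$ times the metric. Hence $\langle\nu,x\rangle>0$ along $\Gamma$, and $\Sigma$ is transverse to $P$ there, as in [2]. We may suppose that $\Sigma$ lies above $P$ near $\Gamma$.

A **slice** is a connected component of the intersection of $\Sigma$ with a transverse horizontal hyperplane other than $P$. By Sard's theorem, the slices cover a dense subset of $\Sigma$. Each slice bounds a **region** in its hyperplane. Applying Proposition 2.1.1 at the point of the slice furthest from the origin, we see that $\nu$ points out of this region.

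Let $m$ be the winding number of the cycle $\Sigma\cup D$. It vanishes at infinity, drops by $1$ on crossing $\Sigma$ in the direction of $\nu$, and rises by $1$ on crossing $D$ upwards. In each transverse horizontal hyperplane, $m(x)$ is the number of regions containing $x$.

**2.2 - Reflection.** We adapt Alexandrov's method (c.f. also [5]). A **chord** is a maximal open segment, parallel to the first axis, contained in a region. Let $t$ be the supremum of the first coordinates of the midpoints of chords. Let $x\mapsto x^*$ be the reflection in $\{x_1=t\}$. If $x_1>t$, then every region containing $x$ contains $x^*$. Thus, wherever both sides are defined:
$$m(x^*)\geq m(x)\quad\text{for }x_1>t.\tag{1}$$

**Proposition 2.2.1.** $t\leq0$.

**Proof:** Suppose that $t>0$. Let $Y$ be the set of $x\in\Sigma$ with $x_1\geq t$ such that $(x,x^*)$ is a limit of pairs of points lying on a common slice, and such that $\nu_1(x)=0$ if $x=x^*$. This set is closed. A maximising sequence of chords shows that it is non-empty.

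Let $x\in Y$. A slice close to $P$ lies either close to $\Gamma$, or over a fixed compact subset of $D$, or over a fixed compact subset of $P\setminus\overline D$. Thus, if $x\in P$, then $x$ and $x^*$ lie both in $\Gamma$, both in $D$, or both outside $\overline D$. The first case is impossible. Indeed, if $x\neq x^*$, it gives $t=0$, and if $x=x^*$, it gives $\nu_1(x)=\langle\nu,x\rangle t>0$.

If $x\in D$, subtract $1$ from $m$ above $P$. This does not affect (1). Near each of $x$ and $x^*$, the function $m$ now takes two consecutive values, one on each side of $\Sigma$. These values are the same at both points, since they are constant along a slice. By (1), the mirror image of $\Sigma$ touches $\Sigma$ from one side at $x^*$, with the same normal. By the strong maximum principle, or by Hopf's lemma if $x=x^*$, the two coincide near $x^*$.

Let $y\in\Sigma$ be close to $x$, with $y_1>t$, and suppose that $y$ lies on a slice bounding the region $U$. Then $y^*\in\overline U\cap\Sigma$, and $m$ takes the same values near $y^*$ as near $y$. Slices inside $U$ carry larger values of $m$, so $y^*\in\partial U$ and $y\in Y$. By density, $Y$ is open in $\Sigma\cap\{x_1\geq t\}$. Thus $Y\cup Y^*$ is open and closed in $\Sigma$ and misses $\Gamma$. This is absurd. □

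**Proposition 2.2.2.** *$\Sigma$ is a spherical cap.*

**Proof:** Proposition 2.2.1 applies in every horizontal direction. Hence $m$, and therefore $\Sigma$, is invariant under reflection in every hyperplane containing the vertical axis. Since $\partial\Sigma$ is connected, the profile curve of $\Sigma$ meets the axis, at an umbilic point of curvature $k$.

Near this point, let $s$ be the distance to the axis, and let $\kappa_m$ and $\kappa_p$ be the principal curvatures along meridians and parallels. Then $s\,d\kappa_p/ds=\kappa_m-\kappa_p$. By ellipticity, $(\kappa_m-k)(\kappa_p-k)\leq0$. Thus $(\kappa_p-k)^2$ is non-increasing, and so vanishes. Away from the axis, the profile solves a regular ODE. It is therefore a circular arc. □

## 3 - The Linear Problem.

**3.1 - A branched cover of the sphere.** From now on, $F$, $p$ and $q$ are as in Theorem 1.3.2, and all functions and hypersurfaces are invariant under $O(p)\times O(q)$. The orbit of $(y_1,y_2,y_3)\in\mathbb R^p\times\mathbb R^q\times\mathbb R$ has coordinates $\xi=(|y_1|,|y_2|,y_3)$. On the unit sphere we write
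$$\xi=(\operatorname{sech}\eta\cos\vartheta,\ \operatorname{sech}\eta\sin\vartheta,\ \tanh\eta),\qquad0\leq\vartheta\leq\pi/2.$$
The Jacobi operator of the sphere is
$$J=\Delta+n=\cosh^2\eta\,\big(\partial_\eta^2-(n-2)\tanh\eta\,\partial_\eta+\Delta_0\big)+n,$$
where $\Delta_0=\partial_\vartheta^2+((q-1)\cot\vartheta-(p-1)\tan\vartheta)\partial_\vartheta$ is the Laplacian of $S^{n-1}$. Its solutions depending only on $\eta$ and regular at a pole are the multiples of $\tanh\eta$.

Choose $\omega=(\psi,\eta_0)\in\,]0,\pi/2[\,\times\,]0,1]$. The sphere $\Gamma=\{\eta=\eta_0\}$ bounds a small cap $S=\{\eta\geq\eta_0\}$ and a large cap $L$. Since $\tanh\eta>0$ on $S$, the maximum principle holds there for $J$. Divide $\Gamma$ into
$$I_1=\{\vartheta\leq\psi\}\cong S^{p-1}\times D^q,\qquad I_2=\{\vartheta\geq\psi\}\cong D^p\times S^{q-1}.$$
Take two copies $S_1,S_2$ of $S$, and glue $S_j$ to $L$ along $I_j$. Let $\mathcal M$ be the resulting manifold and $\pi:\mathcal M\to S^n$ the projection. Then $\pi$ maps $\partial\mathcal M$ bijectively onto $\Gamma$. The two caps are attached to $L$ as the $p$-handle and the $q$-handle of the standard decomposition of $S^p\times S^q$. Thus $\mathcal M$ is this product minus an open ball.

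Let $o$ be the point of the orbit space corresponding to $I_1\cap I_2$. A Möbius transformation of $\xi$-space gives coordinates $X=(x,y,\tau)$ centred at $o$ such that:

(1) the sphere is $\{\tau=0\}$, with outward normal $e_3$;

(2) $\Gamma$ is the $x$-axis, $S$ lies in $\{y\geq0\}$, and $x$ increases with $\vartheta$; and

(3) $|d\xi|^2=e^{2\varphi}|dX|^2$, with $\varphi(0)=0$.

Set $\zeta=x+iy$. Near $o$, the orbit space of $\mathcal M$ is a half-disc with coordinate $z$, $\operatorname{Im}z\geq0$, in which $\pi$ is given by $\zeta=z^3/3$. The three consecutive sectors of angle $\pi/3$ correspond to $S_1$, $L$ and $S_2$. We give $\mathcal M$ this smooth structure.

Let $\varrho$ be a function on $S^n$ equal to $|3\zeta|^{1/3}=|z|$ near $o$, and smooth and positive away from $o$. Near $z=0$, the operator $\varrho^4J$ equals $e^{-2\varphi}\Delta_z$ up to lower-order terms with smooth coefficients vanishing at $0$. Its Dirichlet problem on $\mathcal M$ is therefore Fredholm of index $0$. We identify the manifolds $\mathcal M$ for different $\omega$, preserving $z$, so that all data depend smoothly on $\omega$.

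**3.2 - Monotone solutions.** Fix a non-trivial smooth function $f(\eta)\geq0$ supported in $[2,3]$. Let $f_j$ equal $f$ on $S_j$ and $0$ elsewhere.

**Proposition 3.2.1.** *For all $(c_1,c_2)\in\mathbb R^2$, there exist a unique $v\in C^\infty(\mathcal M)$ and a unique $\beta\in\mathbb R^2$ such that*
$$Jv=\beta_1f_1+\beta_2f_2,\qquad v|_{\partial\mathcal M}=0,\qquad v=c_1\operatorname{Im}z+c_2\operatorname{Im}z^2+O(|z|^3).$$
*If $(c_1,c_2)=(0,1)$, then $\partial_\vartheta v<0$ at all interior points where $\xi_1\xi_2\neq0$.*

**Proof:** Consider a solution with $c_1=0$ and $c_2\geq0$. Away from $z=0$, the function $U=\partial_\vartheta v/(\xi_1\xi_2)$ is, like $v$, locally a smooth function of $\xi_1^2$, $\xi_2^2$ and $\xi_3$. Differentiating the equation in $\vartheta$ yields
$$\Delta U+2\langle\nabla\log(\xi_1\xi_2),\nabla U\rangle=(n+2)U.$$
The left-hand side is the Laplacian of $S^{n+4}$ acting on $O(p+2)\times O(q+2)$-invariant functions. The strong maximum principle therefore holds also where $\xi_1\xi_2=0$.

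Now $U$ vanishes on $\partial\mathcal M$ away from $z=0$. Near $z=0$, it is a positive multiple of $-c_2\operatorname{Im}z/|z|^2$ up to a bounded term, and so is bounded above. By the Phragmén–Lindelöf principle, $U\leq0$. If $c_2=1$, it follows that $U<0$ in the interior.

If $c_2=0$, the same argument applied to $-v$ gives $U=0$. Then $v$ depends only on $\eta$ on each cap, and vanishes on its boundary. On $L$, it is a multiple of $\tanh\eta$, and so is zero, since $\eta_0>0$. It thus has zero Cauchy data on $\partial S_j$, and Green's identity with $\tanh\eta$ gives $\beta_j=0$. Hence $v=0$. This proves uniqueness. The problem has index $0$, so existence follows. □

We denote by $(v^0,\beta^0)$ the solution with $(c_1,c_2)=(0,1)$, and by $(v^1,\beta^1)$ the solution with $(c_1,c_2)=(1,0)$. Let $g_j$ be the function on $\Gamma$ given by the boundary values of $v^0|_{S_j}$. It is supported in $I_j$, and $g=g_1+g_2$ gives the boundary values of $v^0|_L$. By Proposition 3.2.1, $g_1>0$ on $I_1\setminus I_2$ and $g_2<0$ on $I_2\setminus I_1$.

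**Proposition 3.2.2.** *In a neighbourhood of any compact set of zeros of $\beta^0$, we have $v^0|_{S_1}-v^0|_{S_2}\geq c_0\varrho^2$ throughout $S$.*

**Proof:** Near $o$, writing $z=\varrho e^{i\theta}$ with $0\leq\theta\leq\pi/3$, the difference is $\sqrt3\varrho^2\cos(2\theta-\pi/3)+O(\varrho^3)$. Elsewhere on $\partial S$ it equals $|g|>0$. When $\beta^0=0$, it is a Jacobi field, and so is positive in the interior of $S$. The result follows by continuity. □

**3.3 - The choice of parameters.** We now show that $\beta^0$ has a zero which survives perturbation.

**Proposition 3.3.1.** *There exist a rectangle $\mathcal R=[\psi_1,\psi_2]\times[\eta_1,1]$ and a continuous family $B(\omega)$ of invertible matrices such that $(\Phi_1,\Phi_2)=B\beta^0$ satisfies:*

*(1) $\Phi_1<0$ when $\psi=\psi_1$, and $\Phi_1>0$ when $\psi=\psi_2$;*

*(2) $\Phi_2>0$ when $\eta_0=1$; and*

*(3) $\Phi_2<0$ when $\eta_0=\eta_1$ and $\Phi_1=0$.*

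**Proof:** We use the normalised measure on $\Gamma$, and write $\bar u$ for the mean of $u$ and $|I_j|$ for the measure of $I_j$. Non-zero eigenvalues of $-\Delta_0$ on invariant functions are at least $2n$. Hence, on either cap, functions with zero mean on every level set of $\eta$ satisfy
$$\int|\nabla u|^2-nu^2\geq\tfrac12\int|\nabla u|^2.$$
For $u$ on $\Gamma$, there is thus a unique Jacobi field $\tilde u$ of this kind, on $S$ or on $L$, with boundary values $u-\bar u$. Set $N_Su=-\partial_\eta\tilde u$ on $\partial S$ and $N_Lu=\partial_\eta\tilde u$ on $\partial L$. The forms $\langle N_Su,u\rangle$ and $\langle N_Lu,u\rangle$ are the same positive multiple of the above integral over the respective caps. Both are comparable to $\|u-\bar u\|^2_{H^{1/2}}$, uniformly for $\eta_0\in[0,1]$.

Let $\chi(\eta)$ solve $J\chi=f$ on $S$ with $\chi(\eta_0)=0$. By Hopf's lemma, $\lambda:=-\chi'(\eta_0)>0$. We have
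$$v^0=\tilde g+\bar g\,\frac{\tanh\eta}{\tanh\eta_0}\ \text{ on }L,\qquad v^0=\tilde g_j+\bar g_j\,\frac{\tanh\eta}{\tanh\eta_0}+\beta^0_j\chi\ \text{ on }S_j.$$
Set $\sigma=1/(\sinh\eta_0\cosh\eta_0)$. Matching derivatives across $I_j$ gives
$$N_Lg+N_Sg_j=b_j\ \text{ on }I_j,\qquad b_1=-\sigma\bar g_2-\lambda\beta^0_1,\quad b_2=-\sigma\bar g_1-\lambda\beta^0_2.\tag{2}$$
In particular,
$$Q:=\langle N_Lg,g\rangle+\langle N_Sg_1,g_1\rangle+\langle N_Sg_2,g_2\rangle=b_1\bar g_1+b_2\bar g_2>0.$$
We define
$$\Phi_1=-\lambda(\beta_1^0\bar g_1-\beta_2^0\bar g_2)=b_1\bar g_1-b_2\bar g_2,\qquad\Phi_2=-\lambda(\beta_1^0\bar g_1+\beta_2^0\bar g_2)=Q+2\sigma\bar g_1\bar g_2.$$
Since $\bar g_1>0>\bar g_2$, the corresponding matrix $B$ is invertible.

*Proof of (1).* We claim that $\Phi_1/Q\to-1/q$ as $\psi\to0$, uniformly in $\eta_0\in\,]0,1]$. Take a sequence with $\psi\to0$ and $\eta_0$ converging in $[0,1]$. Multiply $v^0$ by a positive constant so that $Q=1$. Let $\Gamma_0=\Gamma\cap\{\vartheta=0\}$, which has codimension $q$ in $\Gamma$.

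Since the support of $g_1$ shrinks to $\Gamma_0$, we have $g_1\rightharpoonup0$ in $H^{1/2}$. Testing (2) against a fixed function supported away from $\Gamma_0$ shows that $b_2$ is bounded. Any weak limit $(g_\infty,b_\infty)$ of $(g-\bar g,b_2)$ satisfies $(N_L+N_S)g_\infty=b_\infty$ off $\Gamma_0$. Functions vanishing near $\Gamma_0$ are dense in $H^{1/2}$, so this holds on all of $\Gamma$. Hence $b_\infty=0$ and $g_\infty=0$.

Thus $\tilde g$, $\tilde g_1$ and $\tilde g_2$ tend to $0$ in $L^2$. They also do so in $H^1$ away from $\Gamma_0$, by elliptic estimates. Indeed, along $I_2$, the function $\tilde g_1$ is constant, while $\tilde g$ and $\tilde g_2$ fit together with constant jumps in value and normal derivative, and all these constants tend to $0$.

Let $Y$ be a smooth invariant vector field, tangent to $\Gamma$, and equal to $\vartheta\partial_\vartheta+(\eta-\eta_0)\partial_\eta$ near $\Gamma_0$. For a Jacobi field $u$ on a cap, Rellich's identity reads
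$$2\int_\Gamma\partial_{\rm out}u\;Yu=\int2\langle\nabla_{\nabla u}Y,\nabla u\rangle-\operatorname{div}Y\,(|\nabla u|^2-nu^2).$$
It applies to our three functions. Indeed, since $c_1=0$, their gradients are $O(|\zeta|^{-1/3})$, so the branch locus contributes nothing. The integrand on the right is $(1-q)|\nabla u|^2$, up to errors bounded by multiples of $\operatorname{dist}(\cdot,\Gamma_0)|\nabla u|^2$ and $u^2$. Adding the three identities, using (2), and integrating by parts along $\Gamma$, we obtain
$$-2b_1\langle g_1,\operatorname{div}_\Gamma Y\rangle-2b_2\langle g_2-\bar g_2,\operatorname{div}_\Gamma Y\rangle=1-q+o(1).$$
The second term tends to $0$. Since $g_1\geq0$ and $\operatorname{div}_\Gamma Y=q+o(1)$ on $I_1$, it follows that $b_1\bar g_1\to(q-1)/2q$. Hence $\Phi_1=2b_1\bar g_1-1\to-1/q$, as claimed. Likewise, $\Phi_1/Q\to1/p$ as $\psi\to\pi/2$. This determines $\psi_1$ and $\psi_2$.

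*Proof of (2).* The function $\operatorname{sech}\eta$ solves the separated equation for the eigenvalue $n-1$ of $-\Delta_0$. By Sturm comparison, $\langle N_Su,u\rangle\geq\tanh\eta_0\|u-\bar u\|^2_{L^2}$. By the Cauchy–Schwarz inequality,
$$Q\geq\tanh\eta_0\left(\frac{|I_2|}{|I_1|}\bar g_1^2+\frac{|I_1|}{|I_2|}\bar g_2^2\right)\geq2\tanh\eta_0\,|\bar g_1\bar g_2|.$$
When $\eta_0=1$, we have $\tanh\eta_0>\sigma$, and so $\Phi_2>0$.

*Proof of (3).* Testing (2) against fixed functions supported in $\{\vartheta<\psi_1\}$ and $\{\vartheta>\psi_2\}$ gives $|b_j|\leq C\sqrt Q$, uniformly in $\eta_0$. If $\Phi_1=0$, then $Q=2b_j\bar g_j$, so $|\bar g_j|\geq c_0\sqrt Q$ for both $j$. Hence $\Phi_2\leq(1-2c_0^2\sigma)Q$. This is negative for small $\eta_0$. □

Henceforth $\omega\in\mathcal R$, and all estimates are uniform in $\omega$.

## 4 - The Outer Problem.

**4.1 - Main result.** Let $r>0$ be small and set $\epsilon=r^5$. Choose an invariant tubular neighbourhood $\mathsf T$ of $S^n$, depending smoothly on $\omega$, such that $\partial_t\mathsf T(\cdot,0)$ is the outward unit normal and $\mathsf T(\zeta,t)=(\zeta,e^{-\varphi(\zeta,0)}t)$ near $o$. The **graph** of a function $v$ is the immersion $\mathsf T(\pi,\epsilon v)$. With $\kappa$ its vector of principal curvatures, set
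$$\mathcal N(v)=-\frac{F(\kappa_1-1,\dots,\kappa_n-1)}{\epsilon\,\partial_1F(0)}.$$
By symmetry of $F$, the linearisation of $\mathcal N$ at $0$ is $J$. Near $z=0$, we rescale by
$$Z=z/r,\qquad V=r^{-2}e^{-\varphi(\zeta,0)}v,\qquad V_0=\operatorname{Im}Z^2.$$
The graph is then $X=(r^3Z^3/3,\ r^7V)$.

Write $A(s,t)=\{s\leq|Z|\leq t,\ \operatorname{Im}Z\geq0\}$. Let $D_{\rm out}$ and $D_{\rm in}$ be smooth domains obtained from $A(1,\infty)$ and $A(0,6)$ by rounding off their corners within distance $1/2$. Let $\mathcal M_r\subseteq\mathcal M$ be the domain which coincides with $D_{\rm out}$ near $z=0$ and with $\mathcal M$ elsewhere.

Let $\alpha_0$ be the exponent given by (R) for the operator of Section 5.2, and set $\alpha=\alpha_0/2$. Let $\mathcal X$ be the space of pairs $(\phi,c)$, where $\phi\in C^{2,\alpha}(A(1,2))$ vanishes on the real axis and $c\in\mathbb R$. Let $\mathcal B_R\subseteq\mathcal X$ be the closed ball of radius $R\leq1$. For $(\phi,c)\in\mathcal X$, let $u_{\phi,c}$ be the harmonic function on $D_{\rm out}$ such that $u_{\phi,c}-c\operatorname{Im}Z$ is bounded, and whose boundary values are $\phi$ in $A(1,2)$ and $0$ elsewhere.

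**Proposition 4.1.1.** *For small $r$, and for $(\phi,c)\in\mathcal B_R$, there exist $v\in C^{2,\alpha}(\mathcal M_r)$ and $\beta\in\mathbb R^2$, depending continuously on $(\phi,c,\omega)$, such that:*

*(1) $\mathcal N(v)=\beta_1f_1+\beta_2f_2$;*

*(2) $V=V_0+\phi$ on $\partial D_{\rm out}\cap A(1,2)$, and $v=0$ on the rest of $\partial\mathcal M_r$;*

*(3) $\beta=\beta^0+O(r)$;*

*(4) $|v-v^0|\leq C(R+r)\varrho^2$, and $\|V-V_0\|_{C^2(D_{\rm out}\cap A(1,8))}\leq C(R+r)$; and*

*(5) as $r\to0$, $V-V_0-u_{\phi,c}$ tends to $0$ in $C^\infty(A(4,7))$, uniformly in $(\phi,c,\omega)$.*

**4.2 - Proof of Proposition 4.1.1.** Let $\|\cdot\|_{k,\alpha}$ denote the scale-invariant Hölder norm on $\mathcal M_r$, computed on balls of radius comparable to $\varrho$ in the coordinate $z$. For a fixed small $r_0$, the functionals
$$\ell_j(u)=\int_0^\pi u(r_0e^{i\theta})\sin j\theta\,d\theta,\qquad j=1,2,$$
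are independent on the span of $v^0$ and $v^1$. We claim that, for small $r$, whenever $\ell_1(u)=\ell_2(u)=0$:
$$\|u\|_{2,\alpha}+|\beta|\leq C\|\varrho^6(Ju-\beta_1f_1-\beta_2f_2)\|_{0,\alpha}+C\|u|_{\partial\mathcal M_r}\|_{2,\alpha}.\tag{3}$$

Otherwise, by Schauder estimates, there is a sequence with $r\to0$ and $\sup|u|+|\beta|=1$, along which the right-hand side tends to $0$. At scale $1$, any limit is bounded, so extends across $z=0$, and lies in the span of $(v^0,\beta^0)$ and $(v^1,\beta^1)$. It vanishes by the conditions $\ell_j=0$. The supremum is thus approached at points tending to $z=0$. Rescaling there gives a non-zero bounded harmonic function on a half-plane or on $D_{\rm out}$, with zero boundary values except possibly at the origin. This is absurd, and (3) follows. The linear problem has index $0$, so it is uniquely solvable.

We seek $v=v^0+rc\,v^1+u$ with $\ell_j(u)=0$ and $\|u\|_{2,\alpha}\leq Cr^2$. Such a $v$ is $O(\varrho^2)$. Its gradient and Hessian on the sphere are $O(\varrho^{-1})$ and $O(\varrho^{-4})$, with the corresponding Hölder bounds. Since $\varrho\geq r$, we have $\epsilon\varrho^{-4}\leq r$. The remainder $\varrho^6(\mathcal N(v)-Jv)$ is quadratic. It therefore has norm at most $C\epsilon r^{-2}=Cr^3$, and Lipschitz constant at most $Cr$ as a function of $u$.

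The boundary values required of $u$ are $r^2(\phi-c\operatorname{Im}Z+O(r))$ in $A(1,2)$, and $0$ elsewhere. By (3) and the contraction principle, there is a solution with
$$\|u\|_{2,\alpha}+|\beta-\beta^0-rc\beta^1|\leq Cr^2(R+r).$$
This proves (1) to (4). Any limit of $r^{-2}u$ in the coordinate $Z$ is bounded and harmonic, with boundary values $\phi-c\operatorname{Im}Z$. Interior estimates now give (5). □

## 5 - Necks.

**5.1 - The Legendre transform.** Let $DV$ denote the gradient with respect to $Z^3/3$, viewed as a complex number. Set
$$w=-DV,\qquad V^*(w)=V+\langle Z^3/3,w\rangle.$$
For $V_0$, we have $w=w_0(Z):=-2i/\bar Z$ and $V_0^*=\frac43\operatorname{Im}w^{-2}$. The map $w_0$ sends the upper half-plane onto $\{\operatorname{Re}w>0\}$.

On any fixed half-annulus, the transform $V\mapsto V^*$ is defined and invertible for $V$ close to $V_0$ in $C^2$, after shrinking the domain slightly. It preserves harmonicity, and it exchanges vanishing on the real axis with vanishing on $\{\operatorname{Re}w=0\}$. Moreover,
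$$(V_0+u)^*=V_0^*+u\circ w_0^{-1}+O(\|u\|_{C^1}^2),\tag{4}$$
and similarly for the inverse transform.

The graph of $V$ has unit normal $\nu(w)=(r^4w,1)/\sqrt{1+r^8|w|^2}$ and support function $\langle X,\nu\rangle=r^7\nu_3V^*(w)$. Let $\hat\Omega=w_0(D_{\rm in}\setminus\{0\})$. Let $\Omega$ be the closed hemisphere $\{\nu_1\geq0\}\subseteq S^2$ with the points $\nu(w)$, $w\notin\hat\Omega$, removed. It is a smooth domain, bounded by an arc of the equator $\{\nu_1=0\}$ and a short curve passing around $e_3$.

We write $\gamma=|\nu-e_3|$, so that $\gamma\geq c_0r^4$ on $\Omega$. For a function $h$ on $\Omega$, we set
$$X_h=\nabla h+h\nu,\qquad W_h=dX_h=\nabla^2h+h\operatorname{Id}.$$
Where $W_h$ is invertible, $X_h$ is an immersion with normal $\nu$ and shape operator $W_h^{-1}$. If $h$ vanishes on the equator, then $X_h$ maps the equator into the $x$-axis.

**5.2 - The equation for the support function.** Consider a surface in $X$-space near $0$, with principal curvatures $\kappa_1\geq\kappa_2$ for the flat metric $|dX|^2$. It generates a solution of our equation if and only if
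$$F(e^{-\varphi}\kappa_1+a_0,\ e^{-\varphi}\kappa_2+a_0,\ a_1,\dots,a_{n-2})=0.$$
Here the $a_i(X,\nu)$ are smooth functions which vanish when $\tau=0$ and $\nu=e_3$. With $d=\kappa_1-\kappa_2$, this is equivalent to
$$\kappa_1+\kappa_2=\Theta(d,X,\nu),\tag{5}$$
where $\Theta$ is smooth and even in $d$. By implicit differentiation, with $\theta_0=(1-\delta)/(1+\delta)$:
$$\begin{aligned}|\partial_d\Theta|&\leq\theta_0,&|\Theta|&\leq C(|\tau|+\gamma)+\min(\theta_0d,Cd^2),\\|\partial_x\Theta|+|\partial_y\Theta|&\leq C(d+|\tau|+\gamma),&|\partial_\tau\Theta|+|\nabla_\nu\Theta|&\leq C(1+d).\end{aligned}\tag{6}$$

We first freeze the position. Fix $\ell>0$ small, and let $\mathcal K$ be the set of $k\in C^{1,1}(\Omega)$ such that
$$|k|\leq\ell\gamma,\qquad|\nabla k|\leq\ell,\qquad|\nabla^2k|\leq\ell/\gamma.$$
This set is convex, and compact in $C^1$. For $k\in\mathcal K$, the $\tau$-component of $X_k$ is $O(\gamma)$. Its gradient is $O(1)$, since $dX_k$ takes values in $\nu^\perp$.

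We next modify (5) at small curvature. For a large fixed $M$, set
$$\mu(d,\nu)=\Theta(d',X_k(\nu),\nu)/d',\qquad d'=\max(d,M\gamma).$$
By (6), we may choose $M$ so that $|\mu|$ and $|\partial_d(d\mu)|$ are at most $(1+\theta_0)/2<1$. Also by (6), $\gamma|\nabla_\nu\mu|\leq C$.

Along the curve $\kappa_1+\kappa_2=d\mu(d,\nu)$, both $\kappa_1$ and $-\kappa_2$ are increasing bi-Lipschitz functions of $d$ which vanish at $0$. This curve can therefore be written as $-1/\kappa_2=\Psi(1/\kappa_1,\nu)$, where
$$\Psi(0,\nu)=0,\qquad C^{-1}\leq\partial_t\Psi\leq C,\qquad\gamma|\nabla_\nu\Psi(t,\nu)|\leq Ct.$$
Set $\Psi(t,\nu)=t$ for $t<0$. We consider the uniformly elliptic equation
$$\lambda_{\min}(W_h)+\Psi(\lambda_{\max}(W_h),\nu)=0.\tag{7}$$

Solutions of (7), and differences of solutions, satisfy uniformly elliptic linear equations $\operatorname{Tr}(aW_h)=0$. The function $\nu_1$ satisfies all such equations. This has two consequences.

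**(M1)** The maximum principle holds in $\Omega$. Indeed, suppose that $h\leq0$ on $\partial\Omega$ and that $h>0$ somewhere. Let $t>0$ be minimal such that $h\leq t\nu_1$. By Hopf's lemma, $t\nu_1-h$ is at least a positive multiple of the distance to $\partial\Omega$, and so of $h^+$. This contradicts minimality.

**(M2)** If $h$ vanishes on the equator, then $h/\nu_1$ extends continuously to the open equatorial arc. It satisfies the strong maximum principle both there, by Hopf's lemma, and in the interior.

For a function $b$ on $\partial\hat\Omega$ vanishing on $\{\operatorname{Re}w=0\}$, let $\mathcal Pb$ be the harmonic function on $\hat\Omega$ with these boundary values such that, for some $x_0\in\mathbb R$,
$$\mathcal Pb=x_0\operatorname{Re}w+O(|w|^{-2})\quad\text{at infinity}.$$
To see that it exists and is unique, consider the harmonic function with zero boundary values which equals $\operatorname{Re}w$ plus a bounded term. The bounded term is negative, so it has a non-zero coefficient of $\operatorname{Re}w/|w|^2$. Exactly one multiple of this function therefore cancels that coefficient in the bounded harmonic extension of $b$. The operator $\mathcal P$ is linear, and is bounded from $C^0$ to $C^0_{\rm loc}$. Moreover, $\mathcal PV_0^*=V_0^*$.

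**Proposition 5.2.1.** *Let $R$ and $r$ be small, let $V$ be given by Proposition 4.1.1, and let $k\in\mathcal K$. There is a unique solution $h\in C^{2,\alpha_0}(\Omega)$ of (7) which vanishes on the equatorial arc and equals $r^7\nu_3V^*(w)$ on the rest of $\partial\Omega$. It depends continuously on the data in $C^{2,\alpha}$. Furthermore:*

*(1) $|h|\leq Cr^3\gamma$, $|\nabla h|\leq Cr^3$ and $|\nabla^2h|\leq Cr^3/\gamma$, so that $h\in\mathcal K$;*

*(2) if $h=k$, then $X_h$ solves (5) wherever $W_h\neq0$; and*

*(3) the function $H=h/(r^7\nu_3)$ is bounded in $C^{2,\alpha_0}$ on bounded subsets of $\hat\Omega$, and $H-\mathcal PV^*$ tends to $0$ there in $C^{2,\alpha}$ as $r\to0$, uniformly in the data.*

**Proof:** The boundary values are bounded in absolute value by $Cr^3\nu_1$. By (M1), any solution is unique and satisfies $|h|\leq Cr^3\nu_1\leq Cr^3\gamma$.

On a region where $\gamma$ is comparable to $s$, dilate by $1/s$ and divide $h$ by $r^3s$. The resulting function is bounded. It solves a uniformly elliptic equation with uniformly Lipschitz dependence on the base point. Its boundary values are bounded in $C^3$. By (R), we obtain (1) and the bound in (3).

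Existence follows by the continuity method from the equation $\operatorname{Tr}W_h=0$, after smoothing the operator. Indeed, the above estimates persist, and the linearisations are invertible by (M1). Continuous dependence follows from uniqueness and compactness.

Where $W_h\neq0$, its eigenvalues have opposite signs, and $d$ is comparable to $1/|W_h|$. By (1), $d\geq\gamma/(Cr^3)\geq M\gamma$. The modification of (5) is thus inactive, which proves (2). By (6), it also follows that
$$|\operatorname{Tr}W_h|\leq C|W_h|^2(\gamma+d^2)\leq C(\gamma|W_h|^2+1).$$
On bounded subsets of $\hat\Omega$, we have $\gamma=O(r^4)$ and $W_h=r^{-1}(D^2H+O(r^8))$. Hence $\Delta H=O(r)$. Any limit $H_\infty$ is thus harmonic and $O(\operatorname{Re}w)$, so that
$$H_\infty/\operatorname{Re}w=x_0+x_1|w|^{-2}+O(|w|^{-3}).$$
By (M2), the values of $h/\nu_1=r^3H/\operatorname{Re}w$ beyond any half-circle $|w|=s$ lie between its extreme values on that half-circle. In the limit, $x_0$ lies between the extreme values of $H_\infty/\operatorname{Re}w$ on every large half-circle. Thus $x_1=0$, and (3) follows. □

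For small $R$ and $r$, the function $H$ is therefore close to $V_0^*$ in $C^2$ on $w_0(D_{\rm in}\cap\{|Z|\geq1/2\})$. Let $V_{\rm in}$ be its inverse Legendre transform. It is defined on a $C^1$-small perturbation of $D_{\rm in}\cap\{|Z|\geq1/2\}$, and is close to $V_0$ in $C^2$. Its graph is the corresponding part of the image of $X_h$.

**5.3 - Regularity and embeddedness.** For $s=3,4$, let $\Gamma_s\subseteq\Omega$ be the Gauss image of the curve $|Z|=s$ in the graph of $V_{\rm in}$. Let $\Omega_s$ be the closed part of $\Omega$ bounded by $\Gamma_s$ and the equator which contains $-e_3$.

**Proposition 5.3.1.** *Let $R$ and $r$ be small and suppose that $h=k$. Then $X_h$ maps $\Omega_3$ homeomorphically onto an embedded disc which solves (5). Its boundary consists of $X_h(\Gamma_3)$ and a segment of the $x$-axis, and it is smooth up to both. It meets the $x$-axis only along this segment. Apart from $X_h(\Gamma_3)$, it lies in the open cylinder $|\zeta|<9r^3$.*

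**Proof:** In the gnomonic chart centred at a unit vector $e$, the gradient of $h/\langle\nu,e\rangle$ is the projection of $X_h$ onto $e^\perp$. Its Hessian is congruent to a positive multiple of $W_h$. Thus (Q) applies in every such chart.

*Interior points.* Take $e=e_1$. The $(y,\tau)$-components of $X_h$ define an open, discrete, orientation-reversing map on the interior of $\Omega_3$. This map sends the equator to the origin. After the two axes are rescaled, its restriction to $\Gamma_3$ is $C^1$-close to
$$\theta\mapsto(\sin3\theta,\sin2\theta),\qquad0\leq\theta\leq\pi.$$
This is a regular simple loop based at the origin, with non-parallel end tangents. The boundary of $\Omega_3$ thus traces a Jordan curve once. By the argument principle, the interior of $\Omega_3$ is mapped homeomorphically onto the interior of this curve.

*Boundary points.* Let $\nu_0\in\Omega_3$ lie on the equator. Set $u=h/\nu_1$ and $x_0=u(\nu_0)$, so that $X_h(\nu_0)=x_0e_1$. In the chart centred at $\nu_0$, extend $h-x_0\nu_1$ by odd reflection across the equator. By (Q), its gradient has an isolated zero at $\nu_0$, of some degree $-j$ with $j\geq1$. By the Poincaré–Hopf formula, $2j+2$ arcs of its zero set issue from $\nu_0$. Hence $u-x_0$ takes alternating signs in $j+1$ sectors of $\Omega_4$ at $\nu_0$.

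By (M2), each of these sectors is joined to $\Gamma_4$ by a path along which $u-x_0$ keeps its sign. If $j\geq2$, then $u-x_0$ must change sign at least twice along $\Gamma_4$, since $\Omega_4$ is a disc.

However, along $\Gamma_s$, the function $u/r^3$ is $C^1$-close to $(s^3/3)\cos\theta$. Applying (M2) in $\Omega_3$ gives $|x_0|\leq10r^3$. Thus $u-x_0$ changes sign exactly once along $\Gamma_4$. It follows that $j=1$, and the gradient is a local homeomorphism at $\nu_0$. In particular, $X_h$ is monotone along the equatorial arc, and so is injective on $\Omega_3$.

*Smoothness.* By the two preceding steps, the image of $X_h$ is locally the graph of a Legendre transform, over a disc or a half-disc. The gradient of this function is, up to sign, the inverse of one of the above gradient maps. By (Q), the function is therefore of class $W^{2,s}$ for some $s>2$, and it solves (5) almost everywhere. In the case of a half-disc, it vanishes on the diameter. Its gradient is Hölder continuous, so (R) shows that it is $C^2$ with Hölder continuous Hessian, up to the boundary. Schauder theory then shows that it is smooth.

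Finally, the shape operator is the inverse of $W_h$, and so has negative determinant everywhere. Hence $|\zeta|$ has no interior maximum. The last assertion follows. □

## 6 - Existence.

**6.1 - Matching.** Sections 4 and 5 define a continuous map
$$T_r(\phi,c,k,\omega)=(V_{\rm in}-V_0)|_{A(1,2)}.$$
Its values are bounded in $C^{2,\alpha_0}$, so it is compact into $C^{2,\alpha}$. Define the compact linear operator
$$T'(\phi,c)=\big(\mathcal P(u_{\phi,c}\circ w_0^{-1})\circ w_0\big)\big|_{A(1,2)}.$$

As $r\to0$, the map $T_r$ converges uniformly to the map obtained by transforming $V_0+u_{\phi,c}$, applying $\mathcal P$, transforming back and subtracting $V_0$. By (4), this limit differs from $T'$ by $O(R^2)$ in $C^0$ on a slightly larger half-annulus. The difference is harmonic and vanishes on the real axis, so the same holds in $C^{2,\alpha}(A(1,2))$. Thus, for $(\phi,c)\in\mathcal B_R$:
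$$\|T_r-T'(\phi,c)\|_{C^{2,\alpha}}\leq CR^2+o(1)\quad\text{as }r\to0.\tag{8}$$

**Proposition 6.1.1.** *The operator $\mathcal L(\phi,c)=(\phi-T'(\phi,c),\ \phi(3i/2))$ is an isomorphism of $\mathcal X$.*

**Proof:** It is a compact perturbation of the identity, so it suffices to prove injectivity. Suppose that $\mathcal L(\phi,c)=0$. Set $u'=\mathcal P(u_{\phi,c}\circ w_0^{-1})\circ w_0$. This function is harmonic on $D_{\rm in}\setminus\{0\}$, and $u'=a\operatorname{Im}(1/Z)+O(|Z|^2)$ at $0$, for some $a$.

It agrees with $u_{\phi,c}$ on the boundary of $D_{\rm in}\cap D_{\rm out}$, and so throughout this set. The two functions thus define a single harmonic function on the upper half-plane, which can only be $a\operatorname{Im}(1/Z)+c\operatorname{Im}Z$. The expansion at $0$ gives $c=0$. The condition $\phi(3i/2)=0$ then gives $a=0$. □

**Proposition 6.1.2.** *For every small $R$, and all sufficiently small $r$, there exists $(\phi,c,k,\omega)\in\mathcal B_R\times\mathcal K\times\mathcal R$ such that $T_r=\phi$, $h=k$ and $\beta=0$. For these data, $V_{\rm in}=V$ on $A(2,5)$.*

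**Proof:** Let $\Pi$ be the closest-point projection onto $\mathcal R$. Consider the map
$$(\phi,c,k,\omega)\mapsto\Big(\mathcal L^{-1}\big(T_r-T'(\phi,c),\,0\big),\ h,\ \Pi\big(\omega-B(\omega)\beta\big)\Big).$$
It is continuous and compact. By (8) and Proposition 5.2.1, it sends $\mathcal B_R\times\mathcal K\times\mathcal R$ into itself. By Schauder's theorem, it has a fixed point, at which $T_r=\phi$ and $h=k$.

At this point, $-B\beta$ lies in the outward normal cone of $\mathcal R$ at $\omega$. By Proposition 3.3.1, $-B\beta^0$ lies outside this closed cone at every point of $\partial\mathcal R$. By compactness, the same is true of $-B\beta$ for small $r$. Thus $\omega$ is an interior point, and $\beta=0$.

It remains to compare $V_{\rm in}$ and $V$. Let $O$ be the intersection of their domains. It is a $C^1$-small perturbation of $D_{\rm in}\cap D_{\rm out}$. On $O$, both graphs solve (5). Their difference $e=V_{\rm in}-V$ therefore solves a uniformly elliptic linear equation whose lower-order coefficients tend to $0$ with $r$. Hence $\sup_O|e|\leq2\sup_{\partial O}|e|$.

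Now $e$ vanishes on $\partial D_{\rm out}\cap\partial O$. On the rest of $\partial O$, the two Legendre transforms agree at $w=-DV_{\rm in}$. By Taylor's theorem, this gives $|e|\leq C|De|^2$ there. Interpolating, we obtain
$$\|e\|_{C^0}\leq C\|De\|^2_{C^0}\leq C\|e\|_{C^0}\|e\|_{C^2}\leq C(R+o(1))\|e\|_{C^0}.$$
Hence $e=0$ when $R$ and $r$ are small. □

**6.2 - Proof of main results.**

**Proof of Theorem 1.3.2:** Take the data given by Proposition 6.1.2. Let $\Sigma$ be the union of the graph of $v$ over $\mathcal M\setminus\{|z|<3r\}$ and the hypersurface generated by $X_h(\Omega_3)$.

The two pieces are restrictions of solutions which coincide over $A(2,5)$, and $\beta=0$. By elliptic regularity, $\Sigma$ is a smooth solution of $F(\kappa_1-1,\dots,\kappa_n-1)=0$. Its boundary is $\Gamma$. Its orbit space is obtained from that of $\mathcal M$ by replacing one half-disc with another, so $\Sigma$ is diffeomorphic to $\mathcal M$.

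It remains to prove embeddedness. Distinct points of $\mathcal M$ with the same image under $\pi$ lie in $S_1$ and $S_2$ respectively. Since $\beta^0(\omega)=O(r)$, Proposition 3.2.2 applies. Together with Proposition 4.1.1, (4), it gives
$$v|_{S_1}-v|_{S_2}\geq\big(c_0-C(R+r)\big)\varrho^2>0$$
for small $R$ and $r$. The outer piece is thus embedded. The neck is embedded by Proposition 5.3.1. Finally, apart from their common boundary, the neck lies inside the cylinder $|\zeta|<9r^3$ and the outer piece lies outside it. This completes the proof. □

**Proof of Theorem 1.3.1:** If $\Lambda$ is of type 1, the result is Proposition 2.2.2.

Suppose that $\Lambda$ is of type 2, and write $\mathbf 1=(1,\dots,1)$. For $x\in\mathbb R^n$, let $F(x)$ be the unique $t$ such that $x+(1-t)\mathbf 1\in\Lambda$ and $K(x+(1-t)\mathbf 1)=1$. The function $F$ is smooth and symmetric, $F(0)=0$, and $\partial_iF=\partial_iK/\sum_j\partial_jK$ at the corresponding point of $\Lambda$.

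Since $\Lambda$ is open, it contains $e_i-\delta\mathbf 1$ for all $i$ and some $\delta>0$. By concavity and homogeneity, $DK(y)\geq K(y)>0$ for all $y\in\Lambda$. Taking $y=e_i-\delta\mathbf 1$ gives $\delta\leq\partial_iF\leq1$.

Theorem 1.3.2 now yields a compact connected embedded hypersurface with $K(\kappa)=1$ whose boundary is a round sphere. It is not diffeomorphic to a ball, and so is not a spherical cap. □

## 7 - Bibliography.

[1] Alexandrov A. D., Uniqueness theorems for surfaces in the large. V, *Vestnik Leningrad. Univ.* **13** (1958), no. 19, 5–8

[2] Alías L. J., de Lira J. H. S., Malacarne J. M., Constant higher order mean curvature hypersurfaces in Riemannian spaces, *J. Inst. Math. Jussieu* **5** (2006), 527–562

[3] Alías L. J., Malacarne J. M., Constant scalar curvature hypersurfaces with spherical boundary in Euclidean space, *Rev. Mat. Iberoamericana* **18** (2002), 431–442

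[4] Astala K., Iwaniec T., Martin G., *Elliptic partial differential equations and quasiconformal mappings in the plane*, Princeton University Press, 2009

[5] Brito F., Sa Earp R., Meeks W. H., Rosenberg H., Structure theorems for constant mean curvature surfaces bounded by a planar curve, *Indiana Univ. Math. J.* **40** (1991), 333–343

[6] Caffarelli L., Cabré X., *Fully nonlinear elliptic equations*, AMS Colloquium Publications **43**, 1995

[7] Caffarelli L., Nirenberg L., Spruck J., The Dirichlet problem for nonlinear second-order elliptic equations. III, *Acta Math.* **155** (1985), 261–301

[8] Caffarelli L., Nirenberg L., Spruck J., Nonlinear second-order elliptic equations. V, *Comm. Pure Appl. Math.* **41** (1988), 47–70

[9] Cruz F. F., Nelli B., An extension of Liebmann's theorem to hypersurfaces with boundary, arXiv:2412.03368

[10] Espinar J. M., The spherical cap conjecture for immersed disks, arXiv:2609.24766

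[11] Guan B., Spruck J., Locally convex hypersurfaces of constant curvature with boundary, *Comm. Pure Appl. Math.* **57** (2004), 1311–1331

[12] Kapouleas N., Compact constant mean curvature surfaces in Euclidean three-space, *J. Differential Geom.* **33** (1991), 683–715

[13] Koiso M., Symmetry of hypersurfaces of constant mean curvature with symmetric boundary, *Math. Z.* **191** (1986), 567–574

[14] López R., Open problems on compact constant mean curvature surfaces with boundary, arXiv:2505.01143

[15] Maximo D., Nunes I., Constant mean curvature disks with circular boundary, arXiv:2609.28929

[16] Mazzeo R., Pacard F., Constant mean curvature surfaces with Delaunay ends, *Comm. Anal. Geom.* **9** (2001), 169–237

[17] Nirenberg L., On nonlinear elliptic partial differential equations and Hölder continuity, *Comm. Pure Appl. Math.* **6** (1953), 103–156

[18] Pérez J., Stable embedded minimal surfaces bounded by a straight line, *Calc. Var. Partial Differential Equations* **29** (2007), 267–279

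[19] Silvestre L., Sirakov B., Boundary regularity for viscosity solutions of fully nonlinear elliptic equations, *Comm. Partial Differential Equations* **39** (2014), 1694–1717

[20] Smith G., The Plateau problem for convex curvature functions, arXiv:1008.3545

[21] Trudinger N. S., Wang X.-J., On locally convex hypersurfaces with boundary, *J. Reine Angew. Math.* **551** (2002), 11–32
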